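\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint,a4wide}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\Div}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Id}{\mathrm{Id}}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\HH{\mathcal H}
\def\F{\mathcal F}
\def\E{\mathcal E}
\def\e{\varepsilon}
\def\pa{\partial}

\title{The isoperimetric inequality in periodic media with optimal remainder}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the isoperimetric profile of a periodic Riemannian metric on $\R^n$, and more generally of a periodic anisotropic perimeter with density, equals $c\,m^{(n-1)/n}+O(m^{(n-2)/n})$ for large volumes $m$. The leading term was found by Pansu. We also show that the order of the remainder is optimal in every dimension, even for smooth metrics.
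\end{abstract}
\maketitle

\section{Introduction}

Seen from far away, a periodic metric on $\R^n$ looks like a norm. For lengths the error is completely understood: by a theorem of Burago \cite{Bu} the distance differs from a norm by a bounded amount. His argument also lies behind the optimal rate of homogenization of convex Hamilton--Jacobi equations \cite{TY}. For the area of hypersurfaces the qualitative theory is equally well established, see \cite{CL}, \cite{CT}. In particular Pansu \cite{Pa} proved that the isoperimetric profile of a periodic metric is asymptotic to that of a translation invariant anisotropic perimeter. The limit constant is studied in \cite{BI}, and the convergence of large isoperimetric sets to a Wulff shape in \cite{GN}, \cite{CGN}.

The size of the remainder in Pansu's formula has, as far as we know, remained open, and we are not aware of any rate of convergence valid in all dimensions. Almost linear rates are known for drops on a rough surface \cite{FK} and for the optimal Dirichlet eigenvalue \cite{Fe}, where the limit shapes are spherical caps and ellipsoids. Here instead the limit shape is a convex body which may have facets and about whose curvature nothing is known in general. In this paper we determine the order of the remainder.

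Let $n\geq2$ and $\Lambda\geq1$. Let $\phi(x,p)$ be continuous on $\R^n\times\R^n$, $\Z^n$-periodic in $x$, convex and positively $1$-homogeneous in $p$. Let $\rho$ be a measurable periodic function with mean $1$, and assume that
\[
\Lambda^{-1}|p|\leq\phi(x,p)\leq\Lambda|p|,\qquad \Lambda^{-1}\leq\rho\leq\Lambda .
\]
For a set of finite perimeter $E$ with outer normal $\nu_E$, and for $m>0$, we set
\[
P_\phi(E)=\int_{\pa^*E}\phi(x,\nu_E)\,d\HH^{n-1},\qquad |E|_\rho=\int_E\rho\,dx,\qquad I(m)=\inf\{P_\phi(E):|E|_\rho=m\}.
\]
A periodic metric $g$ with cells of unit volume corresponds to $\rho=\sqrt{\det g}$ and $\phi=\rho\sqrt{g^{-1}p\cdot p}$. Writing $\langle\cdot\rangle$ for the mean over $Q=[0,1)^n$, the homogenized integrand and its Wulff shape are
\[
\bar\phi(p)=\inf_{v\in C^\infty(\R^n/\Z^n)}\langle\phi(\cdot,p+\nabla v)\rangle,\qquad W=\{\xi:\ \xi\cdot p\leq\bar\phi(p)\text{ for all }p\}.
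\]
Our main result is the following.

\begin{thm}\label{thm:main}
There exists $C=C(n,\Lambda)$ such that for all $m\geq1$
\begin{equation}\label{eq:main}
\Big|I(m)-n|W|^{\frac1n}m^{\frac{n-1}{n}}\Big|\leq C\,m^{\frac{n-2}{n}}.
\end{equation}
\end{thm}

Equivalently, in a medium of period $\e$ the least perimeter at fixed volume converges with rate $O(\e)$. Note that $\phi$ need not be smooth, even or strictly convex, and that $C$ does not depend on its modulus of continuity. The exponent cannot be lowered.

\begin{prop}\label{prop:sharp}
For every $n\geq2$ there exist a smooth periodic Riemannian metric on $\R^n$, a constant $c>0$ and volumes $m_k\to\infty$ such that $I(m_k)\leq n|W|^{1/n}m_k^{(n-1)/n}-c\,m_k^{(n-2)/n}$.
\end{prop}

Let us describe the proof. If the boundary of a set of size $R$ is cut into almost flat patches of size $h$, one expects a relative error $1/h+h^2/R^2$, which is never better than $R^{-2/3}$. We need $R^{-1}$. We first obtain this accuracy for sets at bounded distance from a convex body. The result is an analogue of Burago's theorem for convex hypersurfaces.

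\begin{thm}\label{thm:convex}
There exists $L_0=L_0(n,\Lambda)$ such that, for all $L\geq L_0$, $R\geq1$ and every convex body $K\subset B_R$,
\[
\Big|\inf\{P_\phi(G):K+B_{2n}\subset G\subset K+B_L\}-P_{\bar\phi}(K)\Big|\leq C(n,\Lambda,L)\,R^{n-2}.
\]
\end{thm}

To prove it we add the cells one at a time in lexicographic order, as in the sequential cavity method of Gamarnik and Katz \cite{GK}, and compare $K$ with its dilates by submodularity. This yields the upper bound in \eqref{eq:main}.

The main difficulty is the lower bound, since isoperimetric sets are not known to be that close to a convex body. In the spirit of the selection principle of \cite{CiLe}, we first replace a competitor by the solution of a penalized problem. We then follow Gromov's proof of the Wulff inequality by mass transport, in the quantitative form of \cite{FMP}, replacing each value of the transport map by a periodic divergence free field with that mean. These fields are glued on the ellipsoids of a self-concordant barrier of $W$, which adapt to any degeneracy of $\pa W$. One gluing error is absorbed by a Poincar\'e inequality, proved by rearranging flow lines in the manner of \cite{Bu}. Another one is a priori of relative order $R^{-1}\log R$. Its main part does not depend on the competitor, and so it can be estimated by Theorem \ref{thm:convex}.

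The last section contains the proof of Proposition \ref{prop:sharp}.

\section{Notation and Preliminary Results}

Constants $C,c>0$ depend only on $n$ and $\Lambda$ unless otherwise indicated. We write $P$ for the Euclidean perimeter and refer to \cite{AFP} for sets of finite perimeter, the coarea formula and Reshetnyak's theorems. By $\pa E$ we mean the support of $D\chi_E$. The function $\bar\phi$ is the support function of $W$, and $B_{1/\Lambda}\subset W\subset\overline B_\Lambda$. We set $\Omega=\operatorname{int}W$ and $d(\xi)=\dist(\xi,\pa W)$.

A \emph{calibration} is a smooth periodic vector field $z$ such that $\Div z=0$ and $z(y)\cdot q\leq\phi(y,q)$ for all $y,q$. The next lemma is essentially contained in \cite{CL}, \cite{CT}.

\begin{lem}\label{lem:cell}
{\rm(i)} For all $p\in\R^n$ and $\eta>0$ there is a smooth periodic function $v$ such that $|v|\leq C|p|$ and $\langle\phi(\cdot,p+\nabla v)\rangle\leq\bar\phi(p)+\eta$.

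{\rm(ii)} Every $\xi\in\Omega$ is the mean of a calibration.
\end{lem}
\begin{proof}
(i) Let $v$ minimize $\int\phi(y,p+Dv)$ among the $BV$ functions on the torus with zero mean. By mollification and Reshetnyak's continuity theorem it suffices to show that $|v|\leq C|p|$. Comparison with $0$ and the Poincar\'e inequality give $\langle|v|\rangle\leq C|p|$. The level sets of $u=p\cdot x+v$ are minimizers in every ball of radius $1/4$, so they satisfy the usual density estimates. Hence, if $|u-p\cdot x_0|>t$ on a subset of $B_{1/8}(x_0)$ of positive measure, the same holds on a subset of $B_{1/4}(x_0)$ of measure at least $c$. This forces $t\leq C|p|$.

(ii) Write $\xi=t\xi'$ with $0<t<1$ and $\xi'\in W$. The linear functional $p+\nabla v\mapsto\xi'\cdot p$ is dominated by $f\mapsto\langle\phi(\cdot,f)\rangle$. Extending it to $L^1$ by the Hahn--Banach theorem, we get a bounded divergence free field $z'$ with mean $\xi'$ and $z'(y)\cdot q\leq\phi(y,q)$. Since $\phi$ is continuous, a fine enough mollification of $tz'$ is a calibration.
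\end{proof}

We shall use the universal barrier of Nesterov and Nemirovskii, see \cite[Sections 2.1, 2.3 and 2.5]{NN}. It is a function $b\in C^\infty(\Omega)$ with $D^2b>0$ and $b\to\infty$ at $\pa W$, so that $\nabla b:\Omega\to\R^n$ is a diffeomorphism. Setting $|h|_\xi=(D^2b(\xi)h\cdot h)^{1/2}$, it satisfies
\begin{gather}
|h|_\xi<1\ \Longrightarrow\ \xi+h\in\Omega\ \text{ and }\ (1-|h|_\xi)|\cdot|_\xi\leq|\cdot|_{\xi+h}\leq(1-|h|_\xi)^{-1}|\cdot|_\xi,\label{eq:b1}\\
|\nabla b(\xi)\cdot h|\leq C|h|_\xi\quad\text{for }h\in\R^n,\qquad \nabla b(\xi)\cdot(\xi'-\xi)\leq C\quad\text{for }\xi'\in W.\label{eq:b2}
\end{gather}
We also denote by $|\cdot|_\xi$ the induced norms of linear and multilinear maps, and we set $\E(\xi,r)=\{\xi+h:|h|_\xi<r\}$.

\begin{lem}
Let $\xi\in\Omega$, $\xi'\in W$, and let $f\geq0$ be concave on $W$. Then
\begin{gather}
|\xi'-\xi|_\xi+\nabla b(\xi)\cdot(\xi'-\xi)\leq C,\label{eq:b3}\\
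f(\xi')\leq(1+|\xi'-\xi|_\xi)f(\xi),\label{eq:b4}\\
|h|_\xi\leq C|h|/d(\xi),\qquad |\nabla b(\xi)|\leq C/d(\xi),\qquad 1/d(\xi)\leq C(1+|\nabla b(\xi)|).\label{eq:b5}
\end{gather}
In particular $d$ is comparable to $d(\xi)$ on $\E(\xi,1/2)$.
\end{lem}
\begin{proof}
Let $h=\xi'-\xi$, $r=|h|_\xi$ and $\psi(t)=b(\xi+th)$. By \eqref{eq:b1}, applied at $\xi+th$, we have $\psi''(t)\geq r^2/(1+tr)^2$. Thus $\psi'(1/2)-\psi'(0)\geq r^2/(2+r)\geq r-2$. Since $\psi'(1/2)\leq C$ by \eqref{eq:b2}, we get \eqref{eq:b3}. Next, $\xi$ is a convex combination of $\xi'$ and $\xi-h/r\in W$, with weight $1/(1+r)$ on $\xi'$. This gives \eqref{eq:b4}. The first two bounds in \eqref{eq:b5} follow from \eqref{eq:b3} at the points $\xi\pm h$ with $|h|=d(\xi)$, and from \eqref{eq:b2}. The third follows from \eqref{eq:b3} and \eqref{eq:b4} with $\xi'=0$ and $f=d$.
\end{proof}

Finally we recall the partitions of unity associated with a slowly varying metric, see \cite[Section 1.4]{Ho}.

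\begin{lem}\label{lem:part}
Let $|\cdot|_x$ be Euclidean norms indexed by the points of an open set $X\subset\R^n$, with balls $\E(x,r)$. Assume that $|h|_x\leq r_0$ implies $x+h\in X$ and $\frac12|\cdot|_x\leq|\cdot|_{x+h}\leq2|\cdot|_x$. Then for $0<r\leq r_0$ there are points $x_j$ such that the sets $\E(x_j,r/2)$ cover $X$, and a partition of unity $\theta_j\in C_c^\infty(\E(x_j,r))$ with $|D^k\theta_j|_{x_j}\leq C(n,k)r^{-k}$. Moreover, for $1\leq t\leq r_0/r$, each $\E(x,tr)$ meets at most $C(n)t^n$ of the sets $\E(x_j,tr)$.
\end{lem}

Indeed, it is enough to take a maximal family of disjoint balls $\E(x_j,r/16)$, to compare volumes, and to normalize standard bump functions.

\section{A first estimate for convex sets}

A \emph{pattern} is a map $\sigma:\Z^n\to\{0,\frac12,1\}$ which takes the value $\frac12$ finitely many times. A set $G$ is \emph{admissible} for $\sigma$ if it contains the cubes $k+Q$ with $\sigma(k)=1$ and is disjoint from those with $\sigma(k)=0$. For a large open box $U$ with integer vertices, let $\F(\sigma;U)$ be the infimum of the relative perimeter $P_\phi(G;U)$ among admissible sets. We omit $U$ if $\sigma$ has finite support. Taking unions and intersections of admissible sets we get
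\begin{equation}\label{eq:sub}
\F(\sigma\vee\sigma';U)+\F(\sigma\wedge\sigma';U)\leq\F(\sigma;U)+\F(\sigma';U).
\end{equation}
Let $\prec$ be the lexicographic order, let $a\in\{0,1\}$, and let $\sigma$ have finite support. Denote by $\sigma^k$ the pattern equal to $\sigma$ on $\{j\preceq k\}$ and to $a$ elsewhere. Define $\sigma_k$ in the same way using $\{j\prec k\}$, and set
\[
\mu_a(\sigma,k)=\F(\sigma^k;U)-\F(\sigma_k;U).
\]
This does not depend on $U$, provided $U$ contains the closures of $k+Q$ and of the cubes where $\sigma=\frac12$. Adding or removing a cube we see that $|\mu_a|\leq C$.

\begin{lem}\label{lem:marg}
{\rm(a)} If $\sigma(k)=\sigma(k-e_1)=\dots=\sigma(k-e_n)\in\{0,1\}$, then $\mu_a(\sigma,k)=0$.

{\rm(b)} $\F(\sigma)=\sum_k\mu_a(\sigma,k)$ both for $a=0$ and for $a=1$.

{\rm(c)} If $\sigma\leq\tau$ and $\sigma(k)=\tau(k)$, then $\mu_0(\sigma,k)\geq\mu_0(\tau,k)$ and $\mu_1(\sigma,k)\leq\mu_1(\tau,k)$.
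\end{lem}
\begin{proof}
(a) If $\sigma(k)=a$ the two patterns coincide. Otherwise both equal $1-a$ at each $k-e_j$ and $a$ at each $k+e_j$. Switching the cube $k+Q$ then replaces $n$ faces of the boundary by their translates by $e_1,\dots,e_n$, with the same normals. By periodicity the energy is unchanged.

(b) The sum of $\F(\sigma^k;U)-\F(\sigma_k;U)$ over the cubes of a large box $U$ telescopes to $\F(\sigma)$. The terms of the cubes touching $\pa U$ are the same as for the zero pattern. For that pattern the total sum and all the other terms vanish. Hence these terms add up to zero.

(c) Apply \eqref{eq:sub} to $\sigma^k,\tau_k$ if $a=0$, and to $\sigma_k,\tau^k$ if $a=1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:convex}]
We use freely that $P$ and $P_{\bar\phi}$ are mixed volumes. In particular they are monotone on convex bodies, and they increase by at most $C(t)R^{n-2}$ when $K$ is replaced by $K+B_t$.

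Fix $\ell\geq1$. For a polytope $\Pi$ let $\sigma_\Pi$ be the function equal to $1$ on $\Pi$, to $\frac12$ on $(\Pi+B_\ell)\setminus\Pi$ and to $0$ elsewhere. Set $\mu_a(\Pi,x)=\mu_a(\sigma_\Pi(x+\cdot),0)$. By periodicity and Lemma \ref{lem:marg},
\[
F(\Pi):=\int_Q\F(\sigma_\Pi(y+\cdot))\,dy=\int_{N(\Pi)}\mu_a(\Pi,x)\,dx,
\]
where $N(\Pi)$ is the set where the signed distance from $\pa\Pi$, positive outside, lies in $[-1,\ell+1]$. From now on $K+B_1\subset\Pi\subset K+B_2$.

\smallskip
\emph{Step 1. For all $\lambda\geq1$ we have $|F(\Pi)-\lambda^{1-n}F(\lambda\Pi)|\leq C(\ell)R^{n-2}$.}
Let $N'$ be the set of points $x\in N(\Pi)$ with a unique nearest point $\pi(x)\in\pa\Pi$, lying in the relative interior of a facet. The map $\Theta(x)=x+(\lambda-1)\pi(x)$ sends $N'$ injectively into $N(\lambda\Pi)$ and has Jacobian $\lambda^{n-1}$. The polytope $\lambda\Pi-(\lambda-1)\pi(x)$ contains $\Pi$, and $x$ has the same signed distance from both boundaries. Hence by Lemma \ref{lem:marg}(c)
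\[
\mu_0(\Pi,x)\geq\mu_0(\lambda\Pi,\Theta(x)),\qquad \mu_1(\Pi,x)\leq\mu_1(\lambda\Pi,\Theta(x))\qquad\text{for }x\in N'.
\]
The inner parallel sets of $\Pi$ up to distance $1$ contain $K$. Therefore
\begin{gather*}
|N'|\geq(\ell+1)P(\Pi)+P(K)\geq(\ell+2)P(\Pi)-CR^{n-2},\\
|N(\lambda\Pi)|\leq(\ell+2)P(\lambda\Pi+B_{\ell+1})\leq\lambda^{n-1}\big((\ell+2)P(\Pi)+C(\ell)R^{n-2}\big).
\end{gather*}
So $|N(\Pi)\setminus N'|$ and $\lambda^{1-n}|N(\lambda\Pi)\setminus\Theta(N')|$ are at most $C(\ell)R^{n-2}$. Since $|\mu_a|\leq C$, the claim follows by integrating the two inequalities over $N'$.

\smallskip
\emph{Step 2. If $\ell\geq\ell_0(n,\Lambda)$, then $\lambda^{1-n}F(\lambda\Pi)\to P_{\bar\phi}(\Pi)$ as $\lambda\to\infty$.}
Let $G_\lambda$ be admissible for one of the patterns of $\lambda\Pi$, so that $G_\lambda/\lambda\to\Pi$ in measure. For a finite smooth partition of unity $\eta_j$ and calibrations $z_j$, the divergence theorem gives
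\[
\lambda^{1-n}P_\phi(G_\lambda)\geq\int_{G_\lambda/\lambda}\sum_j\nabla\eta_j(x)\cdot z_j(\lambda x)\,dx\longrightarrow\int_{\pa\Pi}\sum_j\eta_j\langle z_j\rangle\cdot\nu_\Pi\,d\HH^{n-1}.
\]
By Lemma \ref{lem:cell}(ii) the supremum of the last integral is $P_{\bar\phi}(\Pi)$.

For the converse write $\Pi=\bigcap_j\{p_j\cdot x\leq h_j\}$, where $p_j$ are the unit normals of the facets. We note that
\begin{equation}\label{eq:fat}
p_j\cdot x\leq\lambda h_j+t\ \text{ for all }j\quad\Longrightarrow\quad\dist(x,\lambda\Pi)\leq2t\qquad(t\geq0).
\end{equation}
Indeed, by scaling let $\lambda=1$, and take $x'\in K$ with $|x-x'|\leq\dist(x,\Pi)+2$. Since $B_1(x')\subset\Pi$, we have $(x+tx')/(1+t)\in\Pi$, and \eqref{eq:fat} follows.

Let $v_j$ be given by Lemma \ref{lem:cell}(i), with $|v_j|\leq C_0$. Let $\psi$ decrease linearly from $1$ to $0$ on $[C_0+2\sqrt n,C_0+2\sqrt n+1]$ and be constant on both sides. For $y\in Q$ set
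\[
w_y(x)=\min_j\psi\big(p_j\cdot(x+y)+v_j(x)-\lambda h_j\big).
\]
By \eqref{eq:fat}, if $\ell_0$ is large the sets $\{w_y>t\}$, $0<t<1$, are admissible for all the patterns of $\lambda\Pi$. Suppose the minimum is attained at $j$ and $\nabla w_y(x)\neq0$. Then $X=x+y$ is within distance $C$ of $\lambda\Pi$ and of its $j$-th hyperplane. Hence $X$ lies in a cylinder $A_j$ with axis $p_j$, whose section has area $\lambda^{n-1}(a_j+o(1))$, where $a_j$ is the area of the $j$-th facet of $\Pi$. Thus
\begin{align*}
\int_Q\int_{\R^n}\phi(x,-\nabla w_y)\,dx\,dy&\leq\sum_j\int_{A_j}\big\langle|\psi'(p_j\cdot X+v_j-\lambda h_j)|\,\phi(\cdot,p_j+\nabla v_j)\big\rangle\,dX\\
&\leq\lambda^{n-1}\sum_j(a_j+o(1))(\bar\phi(p_j)+\eta).
\end{align*}
Since $\eta$ is arbitrary, the coarea formula completes this step.

\smallskip
\emph{Step 3.} We have proved that $|F(\Pi)-P_{\bar\phi}(K)|\leq C(\ell)R^{n-2}$ for $\ell\geq\ell_0$. Let $L_0=\ell_0+4n+2$. Every set $G$ in the statement is admissible for all the patterns of $\Pi$ with $\ell=L+\sqrt n$, and this gives the lower bound. For the upper bound take $\ell=\ell_0$ and replace $K$ by $K+\overline B_{3n}$. Then every admissible set lies between $K+B_{2n}$ and $K+B_{L_0}$.
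\end{proof}

\section{Preliminary Lemmas}

We first construct calibrations and correctors depending smoothly on $\xi\in\Omega$. Apply Lemma \ref{lem:part} to the norms $|\cdot|_\xi$ with radius $r_1=1/(8n)$. Call $\xi_i$ the points and $\vartheta_i$ the partition of unity, and write $|\cdot|_i=|\cdot|_{\xi_i}$. Let $e_{i1},\dots,e_{in}$ be an orthonormal basis for $|\cdot|_i$, with dual basis $q_{il}$, that is $q_{il}\cdot e_{ik}=\delta_{lk}$. Choose calibrations $z_{il}^\pm$ with means $\xi_i\pm e_{il}/2$ and set
\begin{equation}\label{eq:z}
z(\xi,y)=\sum_i\vartheta_i(\xi)\sum_{l,\pm}\Big(\frac1{2n}\pm q_{il}\cdot(\xi-\xi_i)\Big)z_{il}^\pm(y).
\end{equation}
This is a convex combination in which $z_{il}^\pm$ has weight at least $\vartheta_i(\xi)/(4n)$. Thus $z(\xi,\cdot)$ is a calibration, and its mean is $\xi$.

Let $p_{i0}=\nabla b(\xi_i)$ and $p_{il}=p_{i0}+q_{il}$. For $0\leq l\leq n$ let $v_{il}$ be given by Lemma \ref{lem:cell}(i) with $p=p_{il}$ and $\eta=1$, and let $u_{il}(y)=p_{il}\cdot y+v_{il}(y)$. We define
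\begin{gather*}
V_i=\sum_{l=1}^n(v_{il}-v_{i0})e_{il},\qquad V(\xi,y)=\sum_i\vartheta_i(\xi)V_i(y),\qquad S=(\Id+D_yV)D_\xi z,\\
\kappa(\xi)=\big\langle\tr\big(D_\xi V\,S+D_\xi S[V]\big)\big\rangle .
\end{gather*}
Here means are taken in $y$, and $D_\xi S[V]$ is the derivative of $S$ in the direction $V$.

\begin{lem}\label{lem:S}
We have $|V_i|_i\leq C/d(\xi_i)$. If $z,z'$ are calibrations with means in $\E(\xi_i,t)$, then
\begin{equation}\label{eq:flux}
\big\langle|(\Id+DV_i)(z-z')|_i\big\rangle\leq C(1+t).
\end{equation}
Moreover $\langle S\rangle=\Id$. For every $\xi_0\in\Omega$ there is a periodic function $\omega$ with $\langle\omega\rangle\leq C$ such that
\begin{equation}\label{eq:VS}
|D^k_\xi V(\xi,y)|_{\xi_0}\leq C/d(\xi_0),\qquad|D^k_\xi S(\xi,y)|_{\xi_0}\leq\omega(y)\qquad\text{for }\xi\in\E(\xi_0,r_1),\ k\leq2 .
\end{equation}
In particular $|\kappa(\xi)|+|D\kappa(\xi)|_\xi\leq C/d(\xi)$.
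\end{lem}
\begin{proof}
By \eqref{eq:b5} we have $|p_{il}|\leq C/d(\xi_i)$, whence the bound on $V_i$. The function $\phi(\cdot,\nabla u_{il})-z\cdot\nabla u_{il}$ is nonnegative. By \eqref{eq:b2} and \eqref{eq:b3} its mean is at most
\[
1+\max_{\xi'\in W}p_{il}\cdot(\xi'-\xi_i)+p_{il}\cdot(\xi_i-\langle z\rangle)\leq C(1+t).
\]
The same holds for $z'$, so $\langle|(z-z')\cdot\nabla u_{il}|\rangle\leq C(1+t)$. This proves \eqref{eq:flux}, because $y+V_i(y)=\sum_l(u_{il}-u_{i0})e_{il}$.

The columns of $D_\xi z$ are divergence free and $\langle D_\xi z\rangle=\Id$, so $\langle S\rangle=\Id$. On $\E(\xi_0,r_1)$ at most $C$ indices $i$ are involved, and their norms are comparable. The weights in \eqref{eq:z} add up to $1$. Hence $D_\xi z$ and its derivatives are combinations, with bounded coefficients, of differences of the calibrations involved. Thus \eqref{eq:VS} follows from \eqref{eq:flux}.
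\end{proof}

We now pass to a medium of period $\e$, and write $P_\e$ for the perimeter with integrand $\phi(x/\e,p)$. The next lemma turns a map with values in $\Omega$ into an oscillating field with almost the same divergence.

\begin{lem}\label{lem:field}
For every $A\geq1$ there are constants $c_A,C_A>0$ with the following property. Let $0<s\leq1$, let $X$ be open and let $T$ be a smooth map with values in $\Omega$. Assume that for each $x\in X$, all norms being taken at $T(x)$,
\[
|DT|\leq A,\quad|D^2T|\leq H(x)\quad\text{on }\{x':|x'-x|_{T(x)}<s\},\qquad\delta(x):=\frac{\e}{d(T(x))}\leq c_As .
\]
Then for $x\in X$ the equation $\xi=T(x+\e V(\xi,y))$ has a smooth solution $\xi(x,y)$, periodic in $y$, with $|\xi-T(x)|_{T(x)}\leq C_A\delta(x)$. The field
\begin{equation}\label{eq:Z}
Z(x)=\int_Qz\big(\xi(x+\e t,x/\e),x/\e\big)\,dt
\end{equation}
satisfies $Z(x)\cdot q\leq\phi(x/\e,q)$. Let $0\leq w\leq1$ have compact support with $\operatorname{spt}w+\e\overline Q\subset X$, and let $\Sigma_w$ be the set of points $x$ such that $w$ is not constant on $x-\e Q$. Then
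\begin{equation}\label{eq:divZ}
\Big|\int w\big(\Div Z-\Div T-\e\kappa(T)\big)\Big|\leq C_A|\Sigma_w|+C_A\int w\,\delta\,\big(\delta+|DT-\Id|_T+H\big).
\end{equation}
\end{lem}
\begin{proof}
Let $\xi_0=T(x)$ and $N_0=DT(x)$. By \eqref{eq:VS}, $\xi\mapsto T(x+\e V(\xi,y))$ maps $\E(\xi_0,r_1)$ into $\E(\xi_0,CA\delta)$ with Lipschitz constant $CA\delta$. So it has a unique fixed point, which is smooth by the implicit function theorem. The inequality for $Z$ is clear.

Let $N=DT(x+\e V(\xi,y))$. Differentiating the equation we get
\[
(D_x+\e^{-1}D_y)\xi=(\Id-\e ND_\xi V)^{-1}N(\Id+D_yV).
\]
Since $\Div_yz=0$, it follows that
\[
\Div Z(x)=\int_Q\Psi(x+\e t,x/\e)\,dt,\qquad\Psi(x,y)=\tr\big((\Id-\e ND_\xi V)^{-1}N\,S(\xi,y)\big).
\]
By \eqref{eq:VS} we have $\langle|\Psi(x,\cdot)|\rangle\leq C_A$. Therefore
\[
\int w\Div Z=\int\!\!\int_Qw(x-\e t)\Psi(x,x/\e-t)\,dt\,dx=\int w\,\langle\Psi(x,\cdot)\rangle\,dx+O(|\Sigma_w|).
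\]
Moreover $N=N_0+O(\delta H)$ and $\xi=\xi_0+\e N_0V(\xi_0,y)+O(\delta^2+\delta H)$. Expanding at $\xi_0$, and using \eqref{eq:VS} and $\langle S\rangle=\Id$, we find
\[
\langle\Psi\rangle=\tr N_0+\e\big\langle\tr\big(N_0D_\xi V\,N_0S+N_0D_\xi S[N_0V]\big)\big\rangle+O(\delta^2+\delta H).
\]
The middle term equals $\e\kappa(\xi_0)+O(\delta|N_0-\Id|_{\xi_0})$, and \eqref{eq:divZ} follows.
\end{proof}

For $M\geq1$ and $\e\leq1/(2M)$ we set $W'=(1-M\e)W$. Then $d\geq cM\e$ on $W'$, $d\leq CM\e$ on $\pa W'$, and
\begin{equation}\label{eq:d2}
\int_{W'}\frac{\e^2}{d^2}\leq C\e .
\end{equation}
The pointwise bound on $\kappa$ only gives $\int_{W'}|\kappa|\leq C|\log\e|$. We remove the logarithm with Theorem \ref{thm:convex} and a cap covering argument of the kind introduced in \cite{ELR}.

\begin{lem}\label{lem:kappa}
If $M\geq M_0(n,\Lambda)$, then $\int_{W'}\kappa\geq-C(M)$.
\end{lem}
\begin{proof}
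For $M_0$ large, Lemma \ref{lem:field} applies to $T(x)=x$, with $s=1/2$, in the $2\sqrt n\e$-neighborhood of $W'$. Let $Z$ be the corresponding field.

Let $J$ be the set of indices $i$ such that $\E(\xi_i,r_1)$ meets $\pa W'$. These ellipsoids cover $\pa W'$, have bounded overlap and lie in $\{d\leq CM\e\}$. Hence
\begin{equation}\label{eq:caps}
\sum_{i\in J}|\E(\xi_i,r_1)|\leq CM\e .
\end{equation}
For $i\in J$ let $f_i(x)=\bar\phi(p_{i0})-p_{i0}\cdot x$. Then $f_i\geq0$ on $W$, and $f_i\leq C_1$ on $\E(\xi_i,r_1)$ by \eqref{eq:b2}. Also $\e|v_{i0}|\leq C/M\leq1$. The function
\[
w(x)=\min_{i\in J}\min\big\{1,\big(f_i(x)-\e v_{i0}(x/\e)-C_1-1\big)^+\big\},\qquad x\in W',
\]
vanishes on $\pa W'$, and we extend it by zero. It equals $1$ on $W'$ outside the caps $\mathcal C_i=W'\cap\{f_i\leq C_1+3\}$. On $\mathcal C_i$ we have $p_{i0}\cdot(x-\xi_i)\geq-C$, so \eqref{eq:b3} gives $\mathcal C_i\subset\E(\xi_i,C)$. Then $d\leq CM\e$ on $\mathcal C_i$ by \eqref{eq:b4}. Thus $w=1$ on $W\cap\{d>CM\e\}$ and $|\Sigma_w|\leq C(M)\e$. Since $P_{\bar\phi}(W)=n|W|$, the coarea formula and Theorem \ref{thm:convex} give, after rescaling,
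\begin{equation}\label{eq:w}
\int\phi(x/\e,-\nabla w)\,dx\geq n|W|-C(M)\e .
\end{equation}

At almost every point either $\nabla w=0$, or $-\nabla w(x)=\nabla u_{i0}(x/\e)$ for some $i\in J$ with $x\in\mathcal C_i$. Consider a cube $\e(k+Q)$ containing a point $x_0\in\mathcal C_i$. By \eqref{eq:b5} it lies in $\E(\xi_i,C)$. On its intersection with $W'$, $Z$ is a convex combination of at most $C$ fixed fields $z_{jl}^\pm(x/\e)$, whose means lie in $\E(x_0,C)$. By \eqref{eq:b4}, $f_i\leq C$ at these means. So the nonnegative functions $\phi(\cdot,\nabla u_{i0})-z_{jl}^\pm\cdot\nabla u_{i0}$ have mean at most $C$. Summing over the cubes and over $i$, by \eqref{eq:caps} we obtain
\[
\int\big(\phi(x/\e,-\nabla w)+Z\cdot\nabla w\big)\,dx\leq CM\e .
\]
Together with \eqref{eq:w} this gives $\int w\Div Z\geq n|W|-C(M)\e$. On the other hand \eqref{eq:divZ}, \eqref{eq:d2} and the bound $\e|\kappa|\leq C$ on $W'$ give $\int w\Div Z\leq n|W|+\e\int_{W'}\kappa+C(M)\e$.
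\end{proof}

Next we construct a substitute for the transport map which is Lipschitz in the norms of the barrier.

\begin{lem}\label{lem:T}
Let $E$ be a bounded measurable set with $|E|=|W'|$. There are a measure preserving map $T_0:E\to W'$ and a Lipschitz map $T:\R^n\to\Omega$ such that $d(T)\geq cM\e$, $|DT|_T\leq2n$ almost everywhere, and
\begin{equation}\label{eq:amgm}
\Div T\geq n+c\,|DT-\Id|_T^2+c\,\chi_{\{T\neq T_0\}}\qquad\text{a.e. in }E.
\end{equation}
\end{lem}
\begin{proof}
By Brenier's theorem \cite{Br} there is a convex function $u_0$ whose gradient pushes the Lebesgue measure on $E$ to the image under $\nabla b$ of the Lebesgue measure on $W'$. Let $b^*$ be the Legendre transform of $b$, and set $T_0=\nabla b^*\circ\nabla u_0$. By \eqref{eq:b5}, $\nabla b(W')$ is contained in a closed ball $B$ centered at the origin of radius $C/(M\e)$. Let $A=2n$ and $f(p)=\sup_{x\in E}(p\cdot x-u_0(x))$. Let $h$ be the convex envelope of $f-b^*/A$ on $B$, extended by $+\infty$. Define
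\[
u(x)=\max_{p\in B}\big(p\cdot x-h(p)-b^*(p)/A\big).
\]
Since $b^*$ is uniformly convex on $B$, the maximizer $p(x)=\nabla u(x)$ is unique and Lipschitz. Set $T=\nabla b^*\circ p$. Then $d(T)\geq cM\e$ by \eqref{eq:b5}. The maximizer is characterized by
\begin{equation}\label{eq:subd}
x-\nabla b^*(p)/A\in\pa h(p).
\end{equation}
Since $D^2b(T)DT=D^2u$, the matrix $DT$ is self-adjoint and nonnegative for $|\cdot|_T$. By \eqref{eq:subd} and the monotonicity of $\pa h$, we have $(k-DT\,k/A)\cdot D^2u\,k\geq0$ for all $k$. So the eigenvalues $\lambda_l$ of $DT$ lie in $[0,A]$.

If $F\subset E\cap\{T=T_0\}$, then $|F|\leq|T(F)|\leq\int_F\det DT$. Thus $\det DT\geq1$ a.e. on this set, and there $\Div T-n\geq\sum_l(\lambda_l-1-\log\lambda_l)\geq c\sum_l(\lambda_l-1)^2$.

It remains to show that $A$ is an eigenvalue at a.e. $x\in E$ with $T(x)\neq T_0(x)$, for then $\Div T\geq2n$. Let $p=p(x)$ and $p_0=\nabla u_0(x)\neq p$. If $h(p)=f(p)-b^*(p)/A$, then
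\[
u(x)=p\cdot x-f(p)\leq u_0(x)=p_0\cdot x-f(p_0)\leq p_0\cdot x-h(p_0)-b^*(p_0)/A,
\]
against the uniqueness of the maximizer. Hence $p$ is not a contact point of the envelope, and $h$ is affine on a segment $\{p+tq:|t|\leq1\}$ with $q\neq0$. Then $y=x-T(x)/A$ belongs to $\pa h(p+tq)$. By \eqref{eq:subd}, along the regular curve $x_t=y+\nabla b^*(p+tq)/A$ we have $T(x_t)=A(x_t-y)$. Differentiating at $t=0$ we conclude.
\end{proof}

The last lemma says that a set which is almost calibrated by all the fields $z_{il}^\pm$ oscillates little on the balls of $|\cdot|_i$. For a set of finite perimeter $E$ let
\[
\Sigma=\{\dist(\cdot,\pa E)\leq2\sqrt n\,\e\},\qquad\beta_i(U)=\sum_{l,\pm}\int_{U\cap\pa^*E}\big(\phi(x/\e,\nu_E)-z_{il}^\pm(x/\e)\cdot\nu_E\big)\,d\HH^{n-1}.
\]

\begin{lem}\label{lem:poinc}
There exists $C_2=C_2(n,\Lambda)$ with the following property. Let $x_0\in\R^n$, $U_t=\{x:|x-x_0|_i<t\}$ and $r\geq C_2\e/d(\xi_i)$. Then
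\[
\int_{U_r}\Big|\chi_E-\fint_{U_r}\chi_E\Big|\leq C_2\big(r\,\beta_i(U_{C_2r})+|\Sigma\cap U_{C_2r}|\big).
\]
\end{lem}
\begin{proof}
Lengths and orthogonality refer to $|\cdot|_i$. For $C_2$ large, both $\e|V_i|_i$ and the diameter of $\e Q$ are at most $r$. Let $w$ be a mollification of $\chi_E$ at a Euclidean scale less than $\e$.

Given a unit vector $e=\sum_lc_le_{il}$, set $\zeta=\sum_lc_l(z_{il}^+-z_{il}^-)$. Then $\langle\zeta\rangle=e$ and $|\zeta(x/\e)\cdot D\chi_E|\leq\beta_i$. Let $g=(1+|(\Id+DV_i)\zeta|_i^2)^{1/2}$, so that $1\leq\langle g\rangle\leq C$ by \eqref{eq:flux}. The flow $\dot\gamma=(\zeta/g)(\gamma/\e)$ preserves the measure $g(x/\e)\,dx$ and commutes with $\e\Z^n$. Along it $\gamma+\e V_i(\gamma/\e)$ has speed at most $1$. Hence
\[
|\gamma(t)-\gamma(0)|_i\leq3r\qquad\text{for }0\leq t\leq r .
\]
Let $L$ be a constant to be fixed. For a flow line starting in $\e Q$ set
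\[
\mathcal V(\gamma)=\e^n\sum_k\int_0^r\Big|\frac d{dt}w(k+\gamma(t))\Big|\,dt,\qquad\mathcal V_e=r\int_{U_{(L+4)r}}|\zeta(x/\e)\cdot\nabla w|\,dx,
\]
where the sum runs over the $k\in\e\Z^n$ such that $k+\e Q$ meets $U_{Lr}$. Choose $\gamma(0)\in\e Q$ at random, with density proportional to $g(x/\e)$. By the invariance of the measure, $\mathcal V(\gamma)$ has expectation at most $\mathcal V_e$, and $\gamma(r)-\gamma(0)$ has expectation $re/\langle g\rangle$. So the component of $\gamma(r)-\gamma(0)$ along $e$ is at least $cr$ with probability at least $c$. By Markov's inequality one of these curves satisfies $\mathcal V(\gamma)\leq C\mathcal V_e$.

We repeat this choice $n$ times, taking $e$ orthogonal to the displacements already found. We get curves $\gamma_1,\dots,\gamma_n$ whose displacements $k_l=\gamma_l(r)-\gamma_l(0)$ have length at most $3r$ and span a parallelepiped of volume at least $(cr)^n$ for $|\cdot|_i$. Extend $\Gamma_l=\gamma_l-\gamma_l(0)$ from $[0,r]$ to $\R$ by $\Gamma_l(t+r)=\Gamma_l(t)+k_l$. The continuous map $(t_1,\dots,t_n)\mapsto\sum_l\Gamma_l(t_l)$ differs by at most $6nr$ from the linear isomorphism $\sum_lt_lk_l/r$. By Brouwer's theorem every $h$ with $|h|_i\leq2r$ equals $\sum_l\Gamma_l(t_l)$ for some $|t_l|\leq Cr$. Thus $h$ is a sum of at most $C_3$ vectors $\pm\Gamma_l(t)$ with $t\in[0,r]$, where $C_3$ does not depend on $L$. We fix $L=3C_3+1$.

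Let $a=\Gamma_l(t)$ with $t\in[0,r]$. If $x\in k+\e Q$ and $x,x+a\notin\Sigma$, then $w(x)=w(k+\gamma_l(0))$ and $w(x+a)=w(k+\gamma_l(t))$. Hence
\[
\int_{U_{Lr}}|w(x+a)-w(x)|\,dx\leq\mathcal V(\gamma_l)+2|\Sigma\cap U_{(L+3)r}| .
\]
Adding at most $C_3$ of these inequalities and letting the mollification scale tend to zero, we obtain
\[
\int_{U_r}|\chi_E(x+h)-\chi_E(x)|\,dx\leq Cr\,\beta_i(U_{(L+5)r})+C|\Sigma\cap U_{(L+5)r}| .
\]
The conclusion follows by averaging over $|h|_i\leq2r$.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}

Comparison with balls gives $0\leq I(m)\leq Cm^{(n-1)/n}$, so we may assume that $m$ is large. Write $m=|RW|$. The main term in \eqref{eq:main} is then $n|W|R^{n-1}$. Since $\langle\rho\rangle=1$, the Poincar\'e inequality in each unit cube gives, for every set of finite measure,
\begin{equation}\label{eq:vol}
\big||E|_\rho-|E|\big|\leq CP(E).
\end{equation}

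\begin{proof}[Proof of the upper bound]
By \eqref{eq:vol} and Theorem \ref{thm:convex} with $K=(R+C)W$, there is a bounded set $G$ with $|G|_\rho\geq m$ and $P_\phi(G)\leq n|W|R^{n-1}+CR^{n-2}$. We adjust its volume at a bounded cost.

Let $p$ have rationally independent coordinates. Let $\tau>0$ be smaller than $|p\cdot k|$ for all $k\in\Z^n$ with $0<|k|\leq\operatorname{diam}G$. By Lemma \ref{lem:cell} there are a smooth function $u=p\cdot x+v$, with $v$ periodic, and a calibration $z$ such that $\int_G(\phi(x,\nabla u)-z\cdot\nabla u)<\tau$. The divergence theorem in $G\cap\{u>t\}$ gives, for a.e. $t$,
\[
P_\phi(G\cap\{u<t\})\leq P_\phi(G)+e(t),\qquad e(t)=\int_{G\cap\{u=t\}}\frac{\phi(x,\nabla u)-z\cdot\nabla u}{|\nabla u|}\,d\HH^{n-1},
\]
and $\int e\,dt<\tau$ by the coarea formula. Let $t_0=\sup\{t:|G\cap\{u<t\}|_\rho<m\}$. No two points of $G\cap\{t_0-\tau\leq u\leq t_0\}$ differ by an integer vector, so this set has measure at most $1$. Choose $t\in(t_0-\tau,t_0)$ as above with $e(t)\leq1$. Then $m-\Lambda\leq|G\cap\{u<t\}|_\rho<m$. Adding a distant ball of bounded radius we get $I(m)\leq P_\phi(G)+C$.
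\end{proof}

\begin{proof}[Proof of the lower bound]
We shall fix first a small $s>0$ and then a large $M\geq C/s$, both depending only on $n$ and $\Lambda$. Until then the constants do not depend on $s$ and $M$.

\smallskip
\emph{Step 1. Selection of a regular competitor.}
Let $|E_0|_\rho=m$. We may assume that $P_\phi(E_0)\leq n|W|R^{n-1}$. By the direct method there is a minimizer $G$ of
\[
G\mapsto P_\phi(G)+|G\triangle E_0| .
\]
Then $P_\phi(G)+|G\triangle E_0|\leq P_\phi(E_0)$. By \eqref{eq:vol}, $|G|=|R'W|$ with $|R'-R|\leq C$. Comparison with $G\cup B_r(x)$ and $G\setminus B_r(x)$ yields the standard density estimate $P(G;B_1(x))\geq c$ for all $x\in\pa G$. Hence $\pa G$ is covered by $CR^{n-1}$ balls of radius $2$, and $G$ is bounded. Set $\e=1/(R'+M)$ and $E=\e G$. Then $|E|=|W'|$ and $|\Sigma|\leq C\e$. Since $P_\phi(G)=\e^{1-n}P_\e(E)$, it suffices to prove that
\begin{equation}\label{eq:goal}
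P_\e(E)\geq n|W|-C(s,M)\e .
\end{equation}

\emph{Step 2. Construction of the field.}
Let $T,T_0$ be given by Lemma \ref{lem:T}. Set $\|\cdot\|_x=|\cdot|_{T(x)}$ and $\delta=\e/d(T)\leq C/M$. From $|DT|_T\leq2n$, \eqref{eq:b1} and a continuity argument along segments,
\[
\|T(x+h)-T(x)\|_x\leq8n\|h\|_x\qquad\text{if }\|h\|_x\leq1/(20n).
\]
So Lemma \ref{lem:part} applies to these norms on $\R^n$, with radius $s$. We get points $x_j$ and a partition of unity $\theta_j$ supported in the ellipsoids $D_j=\{\|x-x_j\|_{x_j}<s\}$. We write $tD_j$ for the concentric dilates. The set $D_j^*=9D_j$ contains every $D_k$ which meets $D_j$. On $D_j^*$ all the norms are comparable, so we drop the subscript, and $\delta$ is comparable to $\delta_j=\delta(x_j)$. Define
\[
\tilde T(x)=x+\sum_j\theta_j(x)c_j,\qquad c_j=\fint_{D_j}(T(x)-x)\,dx,\qquad\alpha_j=\fint_{D_j^*}\|DT-\Id\|\leq C .
\]
The Poincar\'e inequality gives $\|c_k-c_j\|\leq Cs\alpha_j$ if $D_k$ meets $D_j$. Therefore on $D_j$
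\begin{equation}\label{eq:smooth}
\|\tilde T-T\|\leq Cs,\qquad\fint_{D_j}\|\tilde T-T\|\leq Cs\alpha_j,\qquad\|D\tilde T-\Id\|+s\|D^2\tilde T\|\leq C\alpha_j .
\end{equation}
The sets $\frac12D_j$ cover $\R^n$. So for $s$ small and $M\geq C/s$, Lemma \ref{lem:field} applies to $\tilde T$ on $\R^n$, with $A=C$, radius $s/8$ and $H\leq C\alpha_j/s$ on $\frac12D_j$. Let $Z$ be the resulting field. Then
\begin{equation}\label{eq:split}
P_\e(E)=\int_E\Div Z+\beta(\R^n),\qquad\beta(U)=\int_{U\cap\pa^*E}\big(\phi(x/\e,\nu_E)-Z\cdot\nu_E\big)\,d\HH^{n-1}\geq0 .
\end{equation}

\emph{Step 3. The oscillation of $E$.}
For each $j$ choose $i$ with $\vartheta_i(T(x_j))\geq c$. We apply Lemma \ref{lem:poinc} with $x_0=x_j$ and $r=18s$, so that $D_j^*\subset U_r$ and $U_{C_2r}\subset CD_j$. For $x\in CD_j$, the points $\xi(x+\e t,x/\e)$ in \eqref{eq:Z} lie in $\E(T(x_j),Cs)$. On this ellipsoid $\vartheta_i\geq c/2$ if $s$ is small. By \eqref{eq:z} it follows that $\beta_i\leq C\beta$ on $CD_j$. These sets have bounded overlap. Hence there are numbers $a_j\in[0,1]$ such that
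\begin{equation}\label{eq:osc}
\sum_jo_j\leq Cs\,\beta(\R^n)+C\e,\qquad\text{where }o_j=\int_{D_j^*}|\chi_E-a_j| .
\end{equation}

\emph{Step 4. Estimate of the errors.}
By \eqref{eq:divZ} with $w=\chi_E$, and by \eqref{eq:smooth},
\[
\int_E\Div Z\geq\int_E\big(\Div\tilde T+\e\kappa(\tilde T)-C\delta^2\big)-\frac Cs\sum_j\delta_j\alpha_j|E\cap D_j|-C\e .
\]
We now replace $\tilde T$ by $T$. The fields $\theta_j(\tilde T-T)$ have compact support, and by \eqref{eq:smooth} their divergence is bounded by $C$. Thus
\[
\Big|\int_E\Div(\tilde T-T)\Big|=\Big|\sum_j\int(\chi_E-a_j)\Div\big(\theta_j(\tilde T-T)\big)\Big|\leq C\sum_jo_j .
\]
By Lemma \ref{lem:S}, $\e|\kappa(\tilde T)-\kappa(T)|\leq C\delta_j\|\tilde T-T\|$ on $D_j$. Moreover, replacing $\chi_E$ by $a_j$ and back,
\[
\int_{E\cap D_j}\|\tilde T-T\|+\alpha_j|E\cap D_j|\leq Ca_j\alpha_j|D_j^*|+Co_j\leq C\int_{E\cap D_j^*}\|DT-\Id\|+Co_j .
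\]
Since $\delta_j\leq Cs$, these estimates give
\[
\int_E\Div Z\geq\int_E\Big(\Div T+\e\kappa(T)-C\delta^2-\frac Cs\,\delta\,\|DT-\Id\|\Big)-C\sum_jo_j-C\e .
\]
By \eqref{eq:osc} we can fix $s$ so small that $C\sum_jo_j\leq\beta(\R^n)+C\e$. Then \eqref{eq:split}, \eqref{eq:amgm} and Young's inequality yield
\[
P_\e(E)\geq n|E|+\int_E\Big(\e\kappa(T)-\frac{C}{s^2}\,\delta^2+c\,\chi_{\{T\neq T_0\}}\Big)-C\e .
\]
The quantities $\e|\kappa(T)|$, $\e|\kappa(T_0)|$ and $\delta$ are at most $C/M$. We fix $M\geq M_0$ so large that the term $c\,\chi_{\{T\neq T_0\}}$ pays for replacing $T$ by $T_0$ in the other two terms. Since $T_0$ is measure preserving, we arrive at
\[
P_\e(E)\geq n|W'|+\e\int_{W'}\kappa-\frac{C}{s^2}\int_{W'}\frac{\e^2}{d^2}-C\e .
\]
Now \eqref{eq:goal} follows from Lemma \ref{lem:kappa} and \eqref{eq:d2}.
\end{proof}

\section{Optimality of the exponent}

We use a layered metric and a set with two flat faces, placed in a favorable position with respect to the layers.

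\begin{proof}[Proof of Proposition \ref{prop:sharp}]
Write $x=(x',t)$, and let $\omega_{n-1}$ be the measure of the unit ball of $\R^{n-1}$. Let $a(t)$ be smooth, even and $1$-periodic, with $a>1$ on $(-\frac14,\frac14)$ and $a=1$ on $[\frac14,\frac34]$. For the metric $g=a^2|dx'|^2+a^{2-2n}dt^2$ we have $\rho=1$ and $\phi=(a^{-2}|p'|^2+a^{2n-2}p_n^2)^{1/2}$. For $\xi\in[-1,1]$ set
\[
f(t,\xi)=\frac{\sqrt{1-a(t)^{2-2n}\xi^2}}{a(t)},\qquad\bar f(\xi)=\int_0^1f(t,\xi)\,dt,\qquad H(t,\xi)=\int_0^t\big(f(\tau,\xi)-\bar f(\xi)\big)\,d\tau .
\]
Note that $\bar f\geq\bar f(1)>0$. The fields $(f(t,\xi)e,\xi)$, with $e\in\R^{n-1}$, $|e|\leq1$ and $|\xi|<1$, are calibrations. Hence $W$ contains $W_0=\{|t|\leq1,\ |x'|\leq\bar f(t)\}$. The function $H$ is periodic and odd in $t$, and
\[
|f_\xi|+|H_\xi|\leq C(1-|\xi|)^{-1/2},\qquad|H_{\xi\xi}|\leq C(1-|\xi|)^{-3/2}.
\]

Let $R=k-\frac14$, with $k$ a large integer. In what follows, functions of $(t,\xi)$ are evaluated at $\xi=t/R$. Define
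\[
E=\{|t|<R,\ |x'|<r(t)\},\qquad r(t)=R\bar f(0)+\int_0^tf_\xi .
\]
Then $r=R\bar f+\psi$, where $\psi=\int_0^tH_{t\xi}=H_\xi-R^{-1}\int_0^tH_{\xi\xi}$. It follows that
\begin{equation}\label{eq:psi}
|\psi(t)|\leq C\min\big\{(1-|t|/R)^{-1/2},\sqrt R\big\}.
\end{equation}
Moreover, since $H_{\xi\xi}$ has zero mean in $t$, $\psi-H_\xi\to0$ uniformly on $|t|\leq\theta R$ for every $\theta<1$. In particular $r>0$ and $m:=|E|=R^n|W_0|+O(R^{n-1})$.

Since $r'=f_\xi$, for a unit vector $e$ we have $\phi(x,(e,-r'))=f-tr'/R$. So the lateral boundary of $E$ has area $\omega_{n-1}\int_{-R}^R\big((n-1)r^{n-2}f-\frac tR(r^{n-1})'\big)\,dt$. We integrate by parts. As $a(\pm R)=1$, the boundary terms cancel the area of the two flat faces, and we get
\[
P_\phi(E)-\frac{n-1}{R}\,m=\omega_{n-1}\int_{-R}^R\Big((n-1)r^{n-2}f-\frac{n-2}{R}\,r^{n-1}\Big)\,dt .
\]
The integrand equals
\[
R^{n-2}\Big(\bar f^{\,n-1}+(n-1)\bar f^{\,n-2}H_t+\frac{(n-1)(n-2)}{R}\,\bar f^{\,n-3}\psi H_t+O(\psi^2/R^2)\Big).
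\]
The first term contributes $R^{n-1}|W_0|$. By \eqref{eq:psi} the integral of $\psi^2/R^2$ tends to zero. So does the integral of the third term in the bracket, by \eqref{eq:psi} and because $H_\xi H_t$ is odd in $t$. Finally $(\bar f^{\,n-2}H)_\xi$ has zero mean in $t$, and $H(R,1)=-\bar f(1)/4$ since $f(\cdot,1)$ vanishes on $[\frac14,\frac34]$. Hence
\[
\int_{-R}^R\bar f^{\,n-2}H_t\,dt=2\bar f(1)^{n-2}H(R,1)-\frac1R\int_{-R}^R(\bar f^{\,n-2}H)_\xi\,dt\longrightarrow-\frac12\bar f(1)^{n-1}.
\]
Setting $\gamma=\frac{n-1}{2}\,\omega_{n-1}\bar f(1)^{n-1}>0$, we have shown that
\[
P_\phi(E)=R^{n-1}|W_0|+\frac{n-1}{R}\,m-(\gamma+o(1))R^{n-2}.
\]
By Taylor's formula at $m=R^n|W_0|$, the first two terms add up to $n|W_0|^{1/n}m^{(n-1)/n}+O(R^{n-3})$. Since $|W_0|\leq|W|$, the proof is complete.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AFP} L. Ambrosio, N. Fusco, D. Pallara, \emph{Functions of bounded variation and free discontinuity problems}, Oxford University Press, 2000.

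\bibitem{Br} Y. Brenier, Polar factorization and monotone rearrangement of vector-valued functions, \emph{Comm. Pure Appl. Math.} 44 (1991), 375--417.

\bibitem{Bu} D. Burago, Periodic metrics, \emph{Adv. Soviet Math.} 9 (1992), 205--210.

\bibitem{BI} D. Burago, S. Ivanov, On asymptotic isoperimetric constant of tori, \emph{Geom. Funct. Anal.} 8 (1998), 783--787.

\bibitem{CL} L. Caffarelli, R. de la Llave, Planelike minimizers in periodic media, \emph{Comm. Pure Appl. Math.} 54 (2001), 1403--1441.

\bibitem{CGN} A. Chambolle, M. Goldman, M. Novaga, Existence and qualitative properties of isoperimetric sets in periodic media, arXiv:1211.1765.

\bibitem{CT} A. Chambolle, G. Thouroude, Homogenization of interfacial energies and construction of plane-like minimizers in periodic media through a cell problem, \emph{Netw. Heterog. Media} 4 (2009), 127--152.

\bibitem{CiLe} M. Cicalese, G. P. Leonardi, A selection principle for the sharp quantitative isoperimetric inequality, \emph{Arch. Ration. Mech. Anal.} 206 (2012), 617--643.

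\bibitem{ELR} G. Ewald, D. G. Larman, C. A. Rogers, The directions of the line segments and of the $r$-dimensional balls on the boundary of a convex body in Euclidean space, \emph{Mathematika} 17 (1970), 1--20.

\bibitem{Fe} W. M. Feldman, Quantitative homogenization of principal Dirichlet eigenvalue shape optimizers, arXiv:2209.01446.

\bibitem{FK} W. M. Feldman, I. C. Kim, Liquid drops on a rough surface, arXiv:1612.07261.

\bibitem{FMP} A. Figalli, F. Maggi, A. Pratelli, A mass transportation approach to quantitative isoperimetric inequalities, \emph{Invent. Math.} 182 (2010), 167--211.

\bibitem{GK} D. Gamarnik, D. Katz, Sequential cavity method for computing free energy and surface pressure, arXiv:0807.1551.

\bibitem{GN} M. Goldman, M. Novaga, Volume-constrained minimizers for the prescribed curvature problem in periodic media, arXiv:1103.5161.

\bibitem{Ho} L. H\"ormander, \emph{The analysis of linear partial differential operators I}, Springer, 1983.

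\bibitem{NN} Y. Nesterov, A. Nemirovskii, \emph{Interior-point polynomial algorithms in convex programming}, SIAM, 1994.

\bibitem{Pa} P. Pansu, Profil isop\'erim\'etrique, m\'etriques p\'eriodiques et formes d'\'equilibre des cristaux, \emph{ESAIM Control Optim. Calc. Var.} 4 (1999), 631--665.

\bibitem{TY} H. V. Tran, Y. Yu, Optimal convergence rate for periodic homogenization of convex Hamilton--Jacobi equations, arXiv:2112.06896.

\end{thebibliography}

\end{document}
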